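\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Sg}[1]{{\bf\Sigma}^0_{#1}}
\newcommand{\Pg}[1]{{\bf\Pi}^0_{#1}}
\newcommand{\Dg}[1]{{\bf\Delta}^0_{#1}}
\newcommand{\pre}{^{-1}\Sg{1+\eta}\subseteq\Sg{1+\xi}}
\newcommand{\dec}{{\rm dec}}
\newcommand{\Fn}{{\rm Fn}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\ran}{{\rm ran}}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\rs}{\upharpoonright}

\begin{document}

\title[Decomposing Borel functions on metrizable spaces]{Decomposing Borel functions on arbitrary metrizable spaces}
\author{Claude}
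\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 03E15, 54H05, 26A21; Secondary 03E35}

\begin{abstract}
We prove the Decomposability Conjecture, at all countable levels, for functions from an absolute Souslin-$\mathcal F$ space of any weight to any metrizable space. Consistently, the Souslin hypothesis is needed at no level: this holds relative to ZFC for separable domains, and relative to a supercompact cardinal for all metrizable domains. Above the Jayne-Rogers level, the conjecture fails for regular ranges.
\end{abstract}
\maketitle

\section{Introduction}

Luzin asked whether the domain of every Borel function can be cut into countably many pieces on which the function is continuous. This already fails in Baire class $1$, and Solecki \cite{solecki} and Pawlikowski-Sabok \cite{PS} identified the canonical obstruction. It remains to recognize the functions that do decompose, with pieces of a prescribed Borel class.

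For $f:X\to Y$, the notation $f^{-1}\Sg m\subseteq\Sg n$ means that preimages of $\Sg m$ sets are $\Sg n$. The notation $f\in\dec(\Sg k,\Dg n)$ means that $X$ has a countable partition into $\Dg n$ sets on each of which $f$ is $\Sg k$-measurable. A metrizable space is \emph{absolute Souslin-$\mathcal F$} if it is obtained by the Souslin operation from closed sets in some, equivalently every, complete metric space containing it. The separable ones are the analytic spaces.

\begin{theorem}[Jayne-Rogers \cite{JR}]\label{JR}
Let $X$ be absolute Souslin-$\mathcal F$, $Y$ metrizable, and $f:X\to Y$. Then
$$f^{-1}\Sg2\subseteq\Sg2\iff f\in\dec(\Sg1,\Dg2).$$
\end{theorem}

Neither space has to be separable here, and by \cite{KMS} it is enough that $Y$ be regular. Under Martin's Axiom the theorem fails for some separable metrizable $X$ \cite[Example 9.3]{BB}, while under determinacy it holds for all separable metrizable spaces \cite{CMS}.

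The expected extension to higher levels has been formulated for separable spaces. \emph{Throughout the article, $1\le\eta\le\xi<\omega_1$.} We write $f\in\dec(\eta,\xi)$ if there are a countable partition $(X_n)$ of $X$ into $\Dg{1+\xi}$ sets and ordinals $\theta_n$ with $\theta_n+\eta\le\xi$ such that each $f\rs X_n$ is $\Sg{1+\theta_n}$-measurable. For finite $m=1+\eta$ and $n=1+\xi$, this says that $f\in\dec(\Sg{n-m+1},\Dg n)$.

\medskip
\noindent{\bf The Decomposability Conjecture} (cf. \cite{andretta,motto,PS}, and \cite{GKN} for infinite levels). If $X$ is analytic, $Y$ is separable metrizable, and $f:X\to Y$, then
\begin{equation}\label{DC}
f\pre\iff f\in\dec(\eta,\xi).
\end{equation}

Semmes \cite{semmes} settled the cases $m\le n=3$ on the Baire space. Ding, Kihara, Semmes and Zhao \cite{DKSZ} extended them to Polish $X$ and separable metrizable $Y$. Building on \cite{kihara}, Gregoriades, Kihara and Ng \cite{GKN} obtained a decomposition at all finite levels, but with $\Dg{n+1}$ pieces, and they proved a transfinite analogue. Day and Marks announced a characterization of the Borel functions that are continuous on countably many $\Pg n$ pieces, assuming projective determinacy \cite{marks}.

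We prove the conjecture in the whole generality of Theorem~\ref{JR}.

\begin{theorem}\label{main}
Let $X$ be an absolute Souslin-$\mathcal F$ space and $Y$ a metrizable space, both of arbitrary weight. Then \eqref{DC} holds for all $f:X\to Y$ and all $1\le\eta\le\xi<\omega_1$.
\end{theorem}

Consistently, the remaining hypothesis on $X$ can be removed at all levels at once.

\begin{theorem}\label{con}
\begin{enumerate}
\item[(a)] Assume CH. In a ccc extension, \eqref{DC} holds for all $\eta,\xi$ and every function from a separable metrizable space to a metrizable space.
\item[(b)] Assume that there is a supercompact cardinal. In a ccc extension, \eqref{DC} holds for all $\eta,\xi$ and every function between metrizable spaces.
\end{enumerate}
\end{theorem}

The next theorem shows that these results are sharp in two respects.

\begin{theorem}\label{sharp}
Let $\xi\ge2$ and $1\le\eta\le\xi$. Then \eqref{DC} fails
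\begin{enumerate}
\item[(a)] for a function from $[0,1]^2$ to a compact perfectly normal space;
\item[(b)] under CH, for a function between separable metrizable spaces.
\end{enumerate}
\end{theorem}

Thus the extension to regular ranges in \cite{KMS} is valid at the Jayne-Rogers level only. Together with \cite{BB}, the last two theorems show that every instance of \eqref{DC} for arbitrary separable metrizable spaces is independent of ZFC. We do not determine the consistency strength of Theorem~\ref{con}(b).

Theorems~\ref{main} and \ref{con} both come from a ZFC theorem about arbitrary functions between metrizable spaces: if $f\pre$ holds after a certain ccc forcing, then $f\in\dec(\eta,\xi)$ in the ground model. We study the forcing in Section 3 and prove this in Section 4. Sections 5, 6 and 7 contain the proofs of Theorems~\ref{main}, \ref{con} and \ref{sharp}.

Several ideas are borrowed. Our forcing is a topological version of the Kumabe-Slaman forcing, and its compactness analysis is modelled on the proof of the Shore-Slaman join theorem \cite{SS}; see also Miller's treatment of eventually different reals \cite{miller81}. The join theorem was first applied to decomposability by Kihara \cite{kihara}, and Louveau's separation theorem by Gregoriades, Kihara and Ng \cite{GKN}. Controlling relative Borel classes through iterated forcing goes back to Miller \cite{miller79}, and our transforms of names imitate those of Vaught \cite{vaught}. Supercompact cardinals were used in nonseparable Borel theory by Fleissner \cite{fleissner}.

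\section{Preliminaries}

{\sl Outside Section 7, all spaces are metrizable, and they need not be separable.} We write $Q=[0,1]^\omega$. For each $1<\beta<\omega_1$, fix a sequence $(\beta_j)_{j<\omega}$ listing every ordinal in $[1,\beta)$ infinitely often. Every $\Sg\beta$ set has a \emph{normal form} $\bigcup_jB_j$ with $B_j\in\Pg{\beta_j}$. Every space has a base $\bigcup_m\mathcal B_m$ in which each $\mathcal B_m$ is a discrete, hence disjoint, family.

Both sides of \eqref{DC} pass to restrictions of $f$, and neither changes when $Y$ is replaced by a larger space.

\begin{proposition}[folklore]\label{folk}
\begin{enumerate}
\item[(i)] If the $O_a$ are pairwise disjoint open sets and $B_a\subseteq O_a$ are $\Sg\beta$, then $\bigcup_aB_a$ is $\Sg\beta$.
\item[(ii)] In the definition of $\dec(\eta,\xi)$, the partition can be replaced by a countable cover by $\Sg{1+\xi}$ sets, or by sets in $\bigcup_{\beta<1+\xi}\Pg\beta$.
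\item[(iii)] If $f\in\dec(\eta,\xi)$, then $f\pre$.
\item[(iv)] If $g:X\to Q$ is $\Sg{\beta'}$-measurable and $g\rs A$ is $\Sg\beta$-measurable, then $A$ is contained in a $\Pg{\max(\beta+1,\beta')}$ set on which $g$ is $\Sg\beta$-measurable.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), work in the open set $\bigcup_aO_a$ and argue by induction on $\beta$, for $\Sg\beta$ and $\Pg\beta$ together, using normal forms. For (ii), take normal forms and make the resulting $\Dg{1+\xi}$ sets disjoint. For (iii), induction on $\eta$ shows that preimages of $\Sg{1+\eta}$ sets under a $\Sg{1+\theta}$-measurable function are $\Sg{1+\theta+\eta}$.

For (iv), let $(N_k)$ be a base of $Q$, and take $\Sg\beta$ sets $E_k\subseteq X$ agreeing with $g^{-1}(N_k)$ on $A$. Let $A'$ consist of those $x$ such that
$$\forall k\,(x\in E_k\Rightarrow g(x)\in\overline{N_k})\quad\text{and}\quad\forall l\,\exists k\,({\rm diam}(N_k)<2^{-l},\ x\in E_k).$$
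Then $A'\supseteq A$ has the required class. For $x\in A'$ and open $W$, we have $g(x)\in W$ iff $x\in E_k$ for some $k$ with $\overline{N_k}\subseteq W$.
\end{proof}

A \emph{local map} on $X$ is a locally constant function defined on an open subset of $X$. For a family $\cH$ of local maps, put
$$\cH(x)=\{h(x):h\in\cH,\ x\in{\rm dom}(h)\}.$$

The ground model is $V$. In a forcing extension, a metric space $X$ from $V$ means \emph{the same set of points with the same metric}. Its old open sets still form a base, and functions on it are unchanged. Only standard spaces such as $Q$ and $\ell_2$ are reinterpreted. The forcing $\Fn(I,2)$ consists of the finite partial functions from $I$ to $2$. For a finite support iteration, $\PP_\gamma$ and $G_\gamma$ denote the first $\gamma$ stages and their generic filter.

\section{Forcing notions that preserve Borel classes}

\begin{definition}
For a $\PP$-name $\dot B$ for a subset of a space $X$, let
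$$\dot B^\Delta=\{x\in X:\text{some condition forces }x\in\dot B\}.$$
We call $\PP$ {\bf $\beta$-tame} if, for every space $X$, the transform $\dot B^\Delta$ is $\Sg\beta$ whenever $\dot B$ is a name for a $\Sg\beta$ subset of $X$. We call it {\bf tame} if this holds for all $1\le\beta<\omega_1$.
\end{definition}

The transform commutes with countable unions. Every forcing is $1$-tame: if $\dot B$ names an open set, then $\dot B^\Delta$ is the union of the old open sets which some condition forces to lie in $\dot B$.

\begin{proposition}\label{down}
Let $\PP$ be $\beta$-tame and $r\in\PP$.
\begin{enumerate}
\item[(i)] If $\dot B$ names a $\Sg\beta$ set, then $\{x:\exists r'\le r\ (r'\Vdash x\in\dot B)\}$ is $\Sg\beta$. If $\dot B$ names a $\Pg\beta$ set, then $\{x:r\Vdash x\in\dot B\}$ is $\Pg\beta$.
\item[(ii)] A set $B\subseteq X$ in $V$ which is $\Sg\beta$ in $V[G]$ is $\Sg\beta$ in $V$.
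\end{enumerate}
\end{proposition}

\begin{proof}
For (i), change the name so that it denotes $\emptyset$ when $r\notin G$, and take complements for the second assertion. For (ii), apply (i) to a condition forcing that $B=\dot B$.
\end{proof}

In particular, for a function in $V$, both $\Sg\beta$-measurability and the property $f\pre$ pass from a tame extension down to $V$.

\begin{lemma}\label{support}
Let $\PP$ be ccc, and let $\dot B_n$ be a name for a subset of $X$ of a given Borel class, for $n<\omega$. There is a countable family $\cH$ of local maps from $X$ to $\PP$ such that each Boolean value $\|x\in\dot B_n\|$ lies in the complete subalgebra generated by $\cH(x)$.
\end{lemma}

\begin{proof}
By normal forms, the $\dot B_n$ are built from countably many names for open sets by complements and countable unions. So it suffices to treat one name $\dot B$ for an open set. Let $\bigcup_m\mathcal B_m$ be a $\sigma$-discrete base. For $O\in\mathcal B_m$, the value $\|O\subseteq\dot B\|$ is the supremum of a countable, possibly empty, set of conditions $r_{O,k}$. Let $h_{m,k}$ have the value $r_{O,k}$ on $O\in\mathcal B_m$ whenever this is defined. Then $\|x\in\dot B\|$ is the supremum of the conditions $h_{m,k}(x)$.
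\end{proof}

\begin{lemma}\label{iterate}
A finite support iteration of tame ccc forcings is tame, and so are its quotients. In particular, $\Fn(I,2)$ is tame for every $I$.
\end{lemma}

\begin{proof}
We show by induction on $\beta$, and for fixed $\beta>1$ by induction on $\gamma$, that $\PP_\gamma/G_{\gamma_0}$ is $\beta$-tame in $V[G_{\gamma_0}]$ for all $\gamma_0\le\gamma$. The quotient is again a finite support iteration, so we write the argument for $\gamma_0=0$. The successor step is clear, since the transform for a two-step iteration is the composition of the two transforms.

Let $\gamma$ be a limit, and let $\dot B=\bigcup_j\dot B_j$ be a normal form. For $\gamma'<\gamma$, put
$$E_{\gamma'}=\{x:\exists j\ \exists r\in\PP_{\gamma'}\ (r\Vdash_{\PP_\gamma}x\in\dot B_j)\}.$$
In $V[G_{\gamma'}]$, the set of points which the trivial condition of $\PP_\gamma/G_{\gamma'}$ forces into $\dot B_j$ is $\Pg{\beta_j}$, by the induction on $\beta$. The set $E_{\gamma'}$ is the $\PP_{\gamma'}$-transform of the union of these sets over $j$. So it is $\Sg\beta$, by the induction on $\gamma$.

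Take $\cH$ for the $\dot B_j$ as in Lemma~\ref{support}, and add the constant map whose value is the trivial condition. Let $\gamma_h(x)<\gamma$ be least with $h(x)\in\PP_{\gamma_h(x)}$. Each $\gamma_h$ is a local map. If $x\in\dot B^\Delta$, then some $\|x\in\dot B_j\|$ is nonzero. This value belongs to the completion of $\PP_{\gamma^*}$, where $\gamma^*=\sup_h\gamma_h(x)$. Since supports are finite, $x\in E_{\gamma_h(x)}$ for some $h$. Hence
$$\dot B^\Delta=\bigcup_{h\in\cH}\ \bigcup_{\gamma'<\gamma}\bigl(\gamma_h^{-1}(\gamma')\cap E_{\gamma'}\bigr),$$
which is $\Sg\beta$ by Proposition~\ref{folk}(i).

Finally, $\Fn(I,2)$ is a finite support iteration of the forcing with two atoms, which is obviously tame.
\end{proof}

Let $\mathcal L$ be the countable family of closed rational boxes in $Q$. It contains a neighborhood base at each point.

\begin{definition}
A condition of $\KK$ is a pair $(s,F)$ of finite sets $s\subseteq\omega\times\mathcal L$ and $F\subseteq\omega\times Q$. We call $s$ its {\bf stem}. Put $(t,F')\le(s,F)$ if $t\supseteq s$, $F'\supseteq F$, and
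$$y\notin L\quad\text{whenever }(i,L)\in t\setminus s\text{ and }(i,y)\in F.$$
For a generic filter, let $C_i$ be the complement in $Q$ of the union of the sets ${\rm int}(L)$ such that $(i,L)$ occurs in one of its stems.
\end{definition}

Two conditions $(s,F)$ and $(s,F')$ have the common extension $(s,F\cup F')$, so $\KK$ is ccc. For $y\in Q\cap V$ we have:
\begin{enumerate}
\item[(K1)] if $i$ does not occur in $s$ and $(i,y)\in F$, then $(s,F)\Vdash y\in\dot C_i$;
\item[(K2)] if $(s,F)\Vdash y\in\dot C_i$, then $(i,y)\in F$.
\end{enumerate}
Indeed, (K1) follows from the definition of the order. If $(i,y)\notin F$, we can add to $s$ a pair $(i,L)$ with $y\in{\rm int}(L)$, which gives (K2).

For a tuple $p\in(\omega\times Q)^k$, we write $(s,p)$ for the condition whose second part is the set of entries of $p$. For $M\subseteq(\omega\times Q)^k$, put
$$E(\dot B,s,M)=\{x\in X:\exists p\in M\ ((s,p)\Vdash x\in\dot B)\}.$$

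\begin{lemma}\label{compact}
If $\dot B$ is a $\KK$-name for a $\Pg\beta$ subset of $X$ and $M$ is compact, then $E(\dot B,s,M)$ is $\Pg\beta$. Consequently, $\KK$ is tame.
\end{lemma}

\begin{proof}
We use induction on $\beta$, and first define a $\Sg\beta$ set $D_t$ for each stem $t$. If $\beta=1$, it is the union of the old open sets which some condition with stem $t$ forces to be disjoint from $\dot B$. If $\beta>1$, take a normal form $X\setminus\dot B=\bigcup_j\dot B_j$ and put
$$D_t=\bigcup_{j,k,l<\omega}E\bigl(\dot B_j,t,(l\times Q)^k\bigr).$$
This is $\Sg\beta$ by the induction hypothesis.

Let $W_t$ be the set of tuples $p$ with $(t,p)\le(s,p)$. It is open, because the members of $\mathcal L$ are closed. We claim that
$$(s,p)\not\Vdash x\in\dot B\iff\exists t\ (p\in W_t\text{ and }x\in D_t).$$
If the left side holds, some extension of $(s,p)$ forces $x$ into an old open set disjoint from $\dot B$, or into some $\dot B_j$. Its stem is the required $t$. Conversely, if $x\in D_t$, then some $(t,F)$ forces $x\notin\dot B$. If also $p\in W_t$, this condition is compatible with $(s,p)$.

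By compactness, $x\notin E(\dot B,s,M)$ iff there is a finite set $T$ of stems with $M\subseteq\bigcup_{t\in T}W_t$ and $x\in\bigcap_{t\in T}D_t$. This is a $\Sg\beta$ condition on $x$.

For tameness, note that if $\bigcup_j\dot B_j$ is a normal form, then its transform is the union of the countably many sets $E(\dot B_j,s,(l\times Q)^k)$.
\end{proof}

\section{The decomposability conjecture in a generic extension}

For $g:X\to Q$ and $1\le\zeta<\omega_1$, let $\cI_\zeta(g)$ be the $\sigma$-ideal generated by the sets $A\subseteq X$ such that $g\rs A$ is $\Sg{1+\theta}$-measurable for some $\theta<\zeta$. No definability of $A$ is required.

All our decompositions come from the next lemma. It recovers $g(x)$ from $x$ when the point $g(x)$ is indispensable for forcing a statement about $x$.

\begin{lemma}\label{key}
Let $g:X\to Q$, let $\dot B$ be a $\KK$-name for a $\Pg\beta$ subset of $X$, let $s$ be a stem, and let $i<\omega$. Denote by $D=D(\dot B,s,i)$ the set of all $x$ such that
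\begin{enumerate}
\item[(a)] $(s,F)\Vdash x\in\dot B$ for some $F$;
\item[(b)] every such $F$ contains $(i,g(x))$.
\end{enumerate}
Then $D$ is a countable union of sets $D\cap E\cap g^{-1}(L)$ on which $g$ is $\Sg\beta$-measurable. Here $L$ is closed, $E$ is $\Pg\beta$, and all points of $E$ satisfy {\rm(a)}.
\end{lemma}

\begin{proof}
Consider the countably many sets $M=(\{i\}\times L)\times M'$, where $L\in\mathcal L$ and $M'$ is a finite product of sets $\{i'\}\times L'$ with $L'\in\mathcal L$, each disjoint from $\{i\}\times L$. Put $E=E(\dot B,s,M)$. If $x\in D$, take $F$ as in (a) and list it without repetitions, starting with $(i,g(x))$. The resulting tuple lies in one of the sets $M$, and then $x\in E\cap g^{-1}(L)$.

Now let $x\in D\cap E\cap g^{-1}(L)$. If $p\in M$ and $(s,p)\Vdash x\in\dot B$, then $(i,g(x))$ is an entry of $p$, and it can only be the first one. So for closed $N\subseteq Q$,
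$$g(x)\in N\iff x\in E\bigl(\dot B,s,(\{i\}\times(L\cap N))\times M'\bigr).$$
The right side is $\Pg\beta$ by Lemma~\ref{compact}.
\end{proof}

\begin{lemma}\label{first}
Let $g:X\to Q$. Suppose that in some $\KK$-generic extension, $g^{-1}(C)$ is $\Sg{1+\xi}$ for every closed $C\subseteq Q$. Then $g\in\dec(1,\xi)$ in $V$.
\end{lemma}

\begin{proof}
Let $r=(s_0,F_0)$ force the hypothesis, and fix an $i$ not occurring in $r$. Put $\beta=1+\xi$. Choose names $\dot B_j$ for $\Pg{\beta_j}$ sets, empty when $r\notin G$, such that $r\Vdash g^{-1}(\dot C_i)=\bigcup_j\dot B_j$. Every condition forces $\dot B_j\subseteq g^{-1}(\dot C_i)$. So by (K2), clause (b) of Lemma~\ref{key} holds for every $\dot B_j$, every $s$ and every $x$.

By (K1), the condition $(s_0,F_0\cup\{(i,g(x))\})$ forces $x\in\bigcup_j\dot B_j$. Hence the sets $D(\dot B_j,s,i)$ cover $X$. Since (b) always holds, the pieces given by Lemma~\ref{key} are just the sets $E\cap g^{-1}(L)$. On each of them $g$ is $\Sg{\beta_j}$-measurable for some $j$. They are $\Sg{1+\xi}$, because $g^{-1}(L)$ is $\Sg{1+\xi}$ in $V$ by Proposition~\ref{down}(ii).
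\end{proof}

In the $\KK$-extension, define the \emph{generic jump} $J:Q\to Q$ by
$$J(y)=(\chi_{C_i}(y))_{i<\omega}.$$
It is $\Sg2$-measurable.

\begin{lemma}\label{jump}
Let $g:X\to Q$ and $1\le\zeta<\omega_1$. If $\KK$ forces $\dot A\in\cI_{\zeta+1}(\dot J\circ g)$, then $\dot A^\Delta\in\cI_\zeta(g)$.
\end{lemma}

\begin{proof}
We may assume that $\dot J\circ g$ is forced to be $\Sg\beta$-measurable on $\dot A$, where $\beta=1+\zeta$. So there are names $\dot B_{i,j}$ for $\Pg{\beta_j}$ subsets of $X$ with
$$\Vdash\ \dot A\cap g^{-1}(\dot C_i)=\dot A\cap\bigcup_j\dot B_{i,j}.$$
Suppose that $r=(s_0,F_0)$ forces $x\in\dot A$, and take an $i$ not occurring in $r$. By (K1), some extension $(s,F_1)$ of $(s_0,F_0\cup\{(i,g(x))\})$ forces $x\in\dot B_{i,j}$ for a particular $j$.

Let $(s,F)$ be any condition with stem $s$ that forces $x\in\dot B_{i,j}$. Then $(s,F\cup F_0)$ extends both $(s,F)$ and $r$, so it forces $g(x)\in\dot C_i$. By (K2) and the choice of $i$, we get $(i,g(x))\in F$. Thus $x\in D(\dot B_{i,j},s,i)$. There are countably many such sets, and each lies in $\cI_\zeta(g)$ by Lemma~\ref{key}.
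\end{proof}

Call a finite support iteration of tame ccc forcings \emph{adequate} if its length is at least $\omega_1$ and its first $\omega_1$ iterands are $\KK$. Each iterand is computed in the corresponding intermediate model.

\begin{theorem}\label{generic1}
Let $X$ be metrizable, $Y$ separable metrizable, and $f:X\to Y$. If $f\pre$ in some generic extension $V[G]$ by an adequate iteration, then $f\in\dec(\eta,\xi)$ in $V$.
\end{theorem}

\begin{proof}
Assume $Y\subseteq Q$. By Lemma~\ref{iterate} and Proposition~\ref{down}, $f\pre$ holds in every $V[G_\gamma]$. Lemma~\ref{first} then gives $f\in\dec(1,\xi)$ in $V$. So we may assume $\eta\ge2$.

For $\delta<\omega_1$, define $J_\delta:Y\to Q$ in $V[G_\delta]$ as follows. The map $J_0$ is the inclusion. Put $J_{\delta+1}=J\circ J_\delta$, where $J$ is the generic jump added at stage $\delta$. For limit $\delta$, put $J_\delta=(J_{\delta'})_{\delta'<\delta}$, identifying $Q^\delta$ with $Q$. By induction, $J_\delta$ is $\Sg{1+\delta}$-measurable. It remains so in larger models, as $Q$ has a countable base.

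Let $\alpha$ be least with $\alpha+\eta>\xi$. Then $1\le\alpha\le\xi$.

\smallskip
{\sl Claim.} For $\delta<\omega_1$, if $\PP_\delta$ forces $\dot A\in\cI_{\alpha+\delta}(\dot J_\delta\circ f)$, then $\dot A^\Delta\in\cI_\alpha(f)$.
\smallskip

This is trivial for $\delta=0$. To pass from $\delta$ to $\delta+1$, apply Lemma~\ref{jump} in $V[G_\delta]$ with $g=J_\delta\circ f$ and $\zeta=\alpha+\delta$, and then the induction hypothesis.

Let $\delta$ be a limit. Splitting $\dot A$ into countably many names, we may assume that $\dot J_\delta\circ f$ is forced to be $\Sg{1+\theta}$-measurable on $\dot A$, for a fixed $\theta<\alpha+\delta$. Consider any $\delta'<\delta$ with $\theta<\alpha+\delta'$. In $V[G_{\delta'}]$, let $A_{\delta'}$ be the set of points which the trivial condition of $\PP_\delta/G_{\delta'}$ forces into $\dot A$. The function $(J_{\delta'}\circ f)\rs A_{\delta'}$ is $\Sg{1+\theta}$-measurable in $V[G_\delta]$, hence in $V[G_{\delta'}]$ by tameness. So $\dot A_{\delta'}^\Delta\in\cI_\alpha(f)$ by the induction hypothesis. Every condition of $\PP_\delta$ lies in such a $\PP_{\delta'}$, so these countably many sets cover $\dot A^\Delta$. The claim is proved.

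Now take $\delta$ with $\alpha+\delta=\xi$. Then $\delta<\eta$. In $V[G_{\delta+1}]$, the set $J_\delta^{-1}(C)$ is $\Pg{1+\delta}$, hence $\Sg{1+\eta}$, for each closed $C\subseteq Q$. So $(J_\delta\circ f)^{-1}(C)$ is $\Sg{1+\xi}$ there. Lemma~\ref{first}, applied in $V[G_\delta]$, gives $X\in\cI_\xi(J_\delta\circ f)$. Let $r\in G_\delta$ force this. Apply the claim to the name that denotes $X$ if $r$ is in the generic filter and $\emptyset$ otherwise. We obtain $X\in\cI_\alpha(f)$ in $V$.

It remains to control the classes of the pieces. Since $f\in\dec(1,\xi)$, the space $X$ is covered by countably many $\Sg{1+\xi}$ sets $X'$, on each of which $f$ is $\Sg{1+\xi'}$-measurable for some $\xi'<\xi$. Each $X'$ is covered by countably many subsets on which $f$ is $\Sg{1+\theta}$-measurable for some $\theta<\alpha$. For such $\theta$ we have $\theta+\eta\le\xi$, and therefore $\theta+1<\xi$. By Proposition~\ref{folk}(iv), applied in $X'$, these subsets can be enlarged to $\Sg{1+\xi}$ sets on which $f$ is still $\Sg{1+\theta}$-measurable.
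\end{proof}

To allow a nonseparable range, we first map it generically into $Q$.

\begin{theorem}\label{generic2}
Let $f:X\to Y$ be any function between metrizable spaces, and let $\lambda$ be infinite and at least the weight of $Y$. If $f\pre$ in some generic extension by $\Fn(\lambda,2)$ followed by an adequate iteration, then $f\in\dec(\eta,\xi)$ in $V$.
\end{theorem}

\begin{proof}
Fix a $\sigma$-discrete base $\bigcup_m\mathcal B_m$ of $Y$. Regard the triples $(k,m,O)$ with $k,m<\omega$ and $O\in\mathcal B_m$ as distinct elements of $\lambda$. Let $c:\lambda\to2$ be the generic function, and put
$$U_{k,m,e}=\bigcup\{O\in\mathcal B_m:c(k,m,O)=e\}\qquad(e=0,1).$$
In $V[c]$ there is a continuous $\pi:Y\to Q$ such that each of these countably many open sets is the preimage of an open set: use the truncated distances to their complements. The function $\pi\circ f$ satisfies the hypothesis of Theorem~\ref{generic1} over $V[c]$. So $\pi\circ f\in\dec(\eta,\xi)$ in $V[c]$.

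Hence there are, in $V$, ordinals $\rho_n<1+\xi$, ordinals $\theta_n$ with $\theta_n+\eta\le\xi$, and names $\dot X_n$ for $\Pg{\rho_n}$ sets, with the following properties. Every condition forces $\dot\pi\circ f$ to be $\Sg{1+\theta_n}$-measurable on $\dot X_n$, and some condition forces $X=\bigcup_n\dot X_n$. For $r\in\Fn(\lambda,2)$, the set
$$X_{n,r}=\{x:r\Vdash x\in\dot X_n\}$$
is $\Pg{\rho_n}$ by tameness.

We show that $f\rs X_{n,r}$ is $\Sg{1+\theta_n}$-measurable. It suffices to consider open sets $\bigcup\mathcal W$ with $\mathcal W\subseteq\mathcal B_m$. Take a $k$ such that no $(k,m,O)$ is in the domain of $r$. For $e=0,1$, let $\dot E_e$ name a $\Sg{1+\theta_n}$ set agreeing with $f^{-1}(\dot U_{k,m,e})$ on $\dot X_n$. Let $c'$ be obtained from $c$ by switching the values at all $(k,m,O)$ with $O\in\mathcal W$. This switch is an automorphism of the forcing which fixes $r$. Let $\dot E$ be a name for $\dot E_0[c]\cap\dot E_1[c']$. If $x\in X_{n,r}$ and $c\supseteq r$, then $x\in\dot X_n[c]\cap\dot X_n[c']$. As $\mathcal B_m$ is disjoint, it follows that
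$$x\in\dot E[c]\iff\exists O\in\mathcal W\ (f(x)\in O\text{ and }c(k,m,O)=0).$$
So for $x\in X_{n,r}$, we have $f(x)\in\bigcup\mathcal W$ iff some extension of $r$ forces $x\in\dot E$. This is $\Sg{1+\theta_n}$ by tameness.

Finally, we assemble the sets $X_{n,r}$ into countably many pieces. Take $\cH$ for the $\dot X_n$ as in Lemma~\ref{support}. For each $x$, there are an $n$ and an $r$ with $x\in X_{n,r}$ such that the domain of $r$ is the union of the domains of finitely many $h_1(x),\dots,h_l(x)\in\cH(x)$. This $r$ is determined by these conditions and the finite binary string listing its values in the order of the coordinates. So there is a countable family $\cH'$ of local maps such that $X$ is covered by the sets
$$\bigcup_r\bigl(h^{-1}(r)\cap X_{n,r}\bigr)\qquad(h\in\cH',\ n<\omega).$$
By Proposition~\ref{folk}(i), each of them is $\Sg{1+\xi}$, and $f$ is $\Sg{1+\theta_n}$-measurable on it.
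\end{proof}

\section{The decomposability conjecture for Souslin-$\mathcal F$ spaces}

We show that on a Souslin-$\mathcal F$ domain the property $f\pre$ survives forcing. Let $(O_l)$ list the rational balls of $\ell_2$. We use the usual universal sets, with $a\in2^\omega$ read as a double sequence:
$$U^1_a=\bigcup\{O_l:\exists k\ a(l,k)=1\},\qquad U^\beta_a=\bigcup_j\bigl(\ell_2\setminus U^{\beta_j}_{(a)_j}\bigr).$$
Fix a real $\varepsilon$ coding these definitions up to level $1+\xi$. We need three known results. A set \emph{separates} $S^0$ from $S^1$ if it contains $S^0$ and misses $S^1$.

\begin{enumerate}
\item[(H)] (Hansell \cite{hansell}.) If $X$ is absolute Souslin-$\mathcal F$, $Y$ is metrizable and $f:X\to Y$ is Borel measurable, then there is a $\sigma$-discrete family $\mathcal A$ of subsets of $X$ such that the preimage of each open set is a union of members of $\mathcal A$.
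\item[(L)] (Louveau \cite{louveau}.) If $S^0,S^1\subseteq\ell_2$ are $\Sigma^1_1(\varepsilon,b)$ and some $\Sg{1+\xi}$ set separates $S^0$ from $S^1$, then so does $U^{1+\xi}_d$ for some $d\in\Delta^1_1(\varepsilon,b)$.
\item[(LS)] (Louveau-Saint Raymond \cite{LSR}; see \cite[21.22, 28.19]{kechris}.) If $S^0,S^1\subseteq\ell_2$ are disjoint analytic sets and no $\Sg{1+\xi}$ set separates $S^0$ from $S^1$, then there is a Cantor set $C\subseteq S^0\cup S^1$ such that $C\cap S^0$ is not $\Sg{1+\xi}$.
\end{enumerate}

\begin{lemma}\label{persist}
Let $X$ be absolute Souslin-$\mathcal F$, $Y$ metrizable, and let $f:X\to Y$ be $\Sg\beta$-measurable for some $\beta<\omega_1$. Suppose that $(f\rs C)\pre$ for every Cantor set $C\subseteq X$. Then $f\pre$ in every ccc extension $V[G]$.
\end{lemma}

\begin{proof}
Embed $X$ and $Y$ in a Hilbert space $\ell_2(\kappa)$, with $\kappa$ infinite. Each point $x$ of it has a countable support $\supp(x)\subseteq\kappa$.

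\smallskip
{\sl Step 1: supports.} There is a countable family $\cH$ of local maps from $X$ to $\kappa$ with
\begin{equation}\label{supp}
\supp(x)\cup\supp(f(x))\subseteq\cH(x)\qquad(x\in X).
\end{equation}
To see this, take $\mathcal A=\bigcup_m\mathcal A_m$ from (H), with each $\mathcal A_m$ discrete. Expand the members $A$ of $\mathcal A_m$ to pairwise disjoint open sets. For nonempty $A$, only countably many $\nu<\kappa$ satisfy $f(x)(\nu)\ne0$ for all $x\in A$. Let $h_{m,k}$ take the $k$-th of these values on the open set around $A$. These maps cover $\supp(f(x))$. Treat the identity map of $X$ in the same way.

\smallskip
{\sl Step 2: coding the separable parts of $f$.} The complement of the graph of $f$ in $X\times\ell_2(\kappa)$ is the union of the sets $(X\setminus f^{-1}(O))\times O$, with $O$ in a $\sigma$-discrete base. It is Borel by Proposition~\ref{folk}(i). Hence the graph has the form $\bigcup_{\sigma\in\omega^\omega}\bigcap_nF_{\sigma\rs n}$, with all $F_t$ closed in $\ell_2(\kappa)^2$.

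Let $\Omega$ be the closed subspace of $\kappa^\omega$ consisting of the injections, where $\kappa$ is discrete. Write $[p]$ for its basic open sets. For $w\in\Omega$ and $u\in\ell_2$, put $w_*u=\sum_nu(n)e_{w(n)}$, where $(e_\nu)$ is the standard basis. The map $(w,u)\mapsto w_*u$ is continuous, and each $w_*$ is an isometry onto a closed subspace. If $\supp(x)\subseteq\ran(w)$, then $w_*(x\circ w)=x$. Moreover, $(x,w)\mapsto x\circ w\in\ell_2$ is continuous at such pairs, since $w'\rs k=w\rs k$ implies
$$\|x'\circ w'-x\circ w\|\le\|x'-x\|+2\,\|x\rs(\kappa\setminus\ran(w\rs k))\|.$$

Let $(N_l)$ list the rational balls of $\ell_2^2$. Let $T$ be the set of triples $(p,t,l)$ such that $(w_*u,w_*v)\notin F_t$ for all $w\in[p]$ and $(u,v)\in N_l$. Put
$$c(w)=\{(t,l,k):(w\rs k,t,l)\in T\}.$$
Identifying $\omega^{<\omega}\times\omega^2$ with $\omega$, we get a continuous map $c:\Omega\to2^\omega$. For $b\in2^\omega$, put
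$$\Gamma_b=\{(u,v):\exists\sigma\in\omega^\omega\ \forall n,l,k\ ((\sigma\rs n,l,k)\in b\Rightarrow(u,v)\notin N_l)\}.$$
Then $\Gamma_{c(w)}=\{(u,v):w_*u\in X,\ f(w_*u)=w_*v\}$.

\smallskip
{\sl Step 3: an absolute statement.} For $a,b\in2^\omega$, consider the analytic sets
\begin{align*}
S^0_{b,a}&=\{u:\exists v\ ((u,v)\in\Gamma_b,\ v\in U^{1+\eta}_a)\},\\
S^1_{b,a}&=\{u:\exists v\ ((u,v)\in\Gamma_b,\ v\notin U^{1+\eta}_a)\}.
\end{align*}
Let $R$ be the set of pairs $(b,a)$ such that $U^{1+\xi}_d$ separates $S^0_{b,a}$ from $S^1_{b,a}$ for some $d\in\Delta^1_1(\varepsilon,b,a)$. The set $R$ is $\Pi^1_1(\varepsilon)$. By the $\Delta$-selection principle, such a $d=d(b,a)$ can be chosen on $R$ so that preimages of clopen sets under this function are coanalytic \cite[Section 4D]{moschovakis}.

We claim that
\begin{equation}\label{R}
(c(w),a)\in R\qquad\text{for all }w\in\Omega,\ a\in2^\omega.
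\end{equation}
The two sets attached to $(c(w),a)$ are disjoint, as $\Gamma_{c(w)}$ is the graph of a function. If \eqref{R} failed, (L) and (LS) would give a Cantor set $C$ inside their union with $C\cap S^0_{c(w),a}\notin\Sg{1+\xi}$. Then the Cantor set $w_*(C)\subseteq X$ and the $\Sg{1+\eta}$ set $w_*(U^{1+\eta}_a)$ would contradict the hypothesis.

Since $c$ is continuous and $R$ is coanalytic, \eqref{R} asserts that a certain tree on $\kappa\times2\times\omega$ is well-founded. So \eqref{R} also holds in $V[G]$. There $\Omega$, $\ell_2$, $\ell_2(\kappa)$ and $R$ are reinterpreted, and $c$ is computed from the old set $T$.

\smallskip
{\sl Step 4: a continuous choice of codes.} From now on we work in $V[G]$. Call $w$ \emph{suitable} for $x\in X$ if $\ran(w)\supseteq\supp(x)\cup\supp(f(x))$. In that case,
\begin{equation}\label{graph}
(x\circ w,f(x)\circ w)\in\Gamma_{c(w)}.
\end{equation}
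Indeed, take $\sigma\in V$ with $(x,f(x))\in\bigcap_nF_{\sigma\rs n}$. Suppose that $(w\rs k,\sigma\rs n,l)\in T$ and $(x\circ w,f(x)\circ w)\in N_l$. Every initial segment of $w$ extends to a $w'\in V$ that is suitable for $x$. By continuity, we can choose such a $w'\in[w\rs k]$ with $(x\circ w',f(x)\circ w')\in N_l$. This contradicts the definition of $T$.

Let $A\subseteq\ell_2(\kappa)$ be $\Sg{1+\eta}$. We must show that $f^{-1}(A)$ is $\Sg{1+\xi}$. The set $\{(w,v):w_*v\in A\}$ is $\Sg{1+\eta}$ in $\Omega\times\ell_2$. So there is a continuous $a:\Omega\to2^\omega$ with $U^{1+\eta}_{a(w)}=\{v:w_*v\in A\}$: code open sets as in Step 2, and then use normal forms.

By \eqref{R}, the function $d(w)=d(c(w),a(w))$ is defined on all of $\Omega$. Preimages of clopen sets under it are complements of Souslin sets, and so have the Baire property. Hence $d$ is continuous on some set $\Omega_0=\bigcap_nD_n$ with all $D_n$ dense open. The set
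$$E=\{(w,u)\in\Omega_0\times\ell_2:u\in U^{1+\xi}_{d(w)}\}$$
is $\Sg{1+\xi}$ in $\Omega_0\times\ell_2$. By \eqref{graph}, if $w\in\Omega_0$ is suitable for $x$, then
\begin{equation}\label{decide}
f(x)\in A\iff(w,x\circ w)\in E.
\end{equation}

\smallskip
{\sl Step 5: eliminating $w$.} For each $n$ and each finite injective sequence $p$ from $\kappa$, choose $q_n(p)\supseteq p$ with $[q_n(p)]\subseteq D_n$. Add to $\cH$ the constant maps with values in $\omega$. Then close it under forming the local maps
$$x\mapsto q_n(\langle h_1(x),\dots,h_k(x)\rangle)(j).$$
The result is a countable family $\cH=\{h_n:n<\omega\}$, and each $\cH(x)$ is infinite.

For $t\in\omega^{<\omega}$, let $X_t$ be the open set of those $x$ at which the values $h_{t(k)}(x)$, $k<{\rm lh}(t)$, are defined and distinct. Put
$$Z_x=\{z\in\omega^\omega:\forall k\ (x\in X_{z\rs k})\},\qquad w(x,z)=(h_{z(k)}(x))_{k<\omega}.$$
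The set $Z_x$ is closed and nonempty, and it meets $[t]$ iff $x\in X_t$. By the closure of $\cH$, comeager many $z\in Z_x$ satisfy $w(x,z)\in\Omega_0$ and $\ran(w(x,z))=\cH(x)$. Call such pairs $(x,z)$ good.

For a good pair, $w(x,z)$ is suitable for $x$ by \eqref{supp}. So the map $(x,z)\mapsto(w(x,z),x\circ w(x,z))$ is continuous on the set of good pairs. By \eqref{decide}, there is a $\Sg{1+\xi}$ set $B\subseteq X\times\omega^\omega$ which contains a good pair $(x,z)$ iff $f(x)\in A$. Therefore $f^{-1}(A)=B^\emptyset$, where
$$B^t=\{x\in X_t:B_x\text{ is nonmeager in }Z_x\cap[t]\}.$$

It remains to check that $B\mapsto B^t$ preserves each class $\Sg\rho$. If $B$ is open, then $B^t$ is the union of the sets $O\cap X_{t'}$ with $O$ open, $t'\supseteq t$ and $O\times[t']\subseteq B$. If $B=\bigcup_jB_j$ is a normal form, then the Baire property of the sections gives
$$B^t=\bigcup_j\ \bigcup_{t'\supseteq t}\Bigl(X_{t'}\setminus\bigl((X\times\omega^\omega)\setminus B_j\bigr)^{t'}\Bigr).$$
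The assertion follows by induction on $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
One direction is Proposition~\ref{folk}(iii). If $f\pre$, then $f$ is $\Sg{1+\xi}$-measurable and Lemma~\ref{persist} applies. So $f\pre$ in every ccc extension, and Theorem~\ref{generic2} gives $f\in\dec(\eta,\xi)$.
\end{proof}

\begin{corollary}
Let $X$ be absolute Souslin-$\mathcal F$, $Y$ metrizable, and let $f:X\to Y$ be $\Sg\beta$-measurable for some $\beta<\omega_1$. If $f\notin\dec(\eta,\xi)$, then $f\rs C\notin\dec(\eta,\xi)$ for some Cantor set $C\subseteq X$.
\end{corollary}

\begin{proof}
Otherwise Lemma~\ref{persist} applies by Proposition~\ref{folk}(iii), and Theorem~\ref{generic2} gives $f\in\dec(\eta,\xi)$.
\end{proof}

\section{The decomposability conjecture for arbitrary domains}

By Proposition~\ref{folk}(iii), only the implication from left to right in \eqref{DC} needs proof.

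\begin{proof}[Proof of Theorem~\ref{con}(a)]
Let $\PP$ be the finite support iteration of $\KK$ of length $\omega_2$. Every real of $V[G]$ has a nice $\PP_\gamma$-name for some $\gamma<\omega_2$. For each such $\gamma$ there are, up to equivalence, only $\aleph_1$ of these names, so CH holds in $V[G_\gamma]$. In $V[G]$, let $X\subseteq Q$, let $Y$ be metrizable, and let $f:X\to Y$ satisfy $f\pre$.

First, $f(X)$ is separable. Otherwise $f$ maps some $X_0\subseteq X$ of size $\aleph_1$ bijectively onto a closed discrete set, and then every subset of $X_0$ is $\Sg{1+\xi}$ in $X_0$. We have $X_0\in V[G_\gamma]$ for some $\gamma<\omega_2$. By tameness of the quotient, all subsets of $X_0$ in $V[G_\gamma]$ are relatively Borel there. This contradicts CH in that model. So we may take $Y=Q$, with a countable base $(N_k)$ of rational boxes.

A \emph{scheme} consists of ordinals $\theta_n$ with $\theta_n+\eta\le\xi$, together with Borel codes for $\Sg{1+\xi}$ sets $X_n\subseteq Q$ and $\Sg{1+\theta_n}$ sets $E_{n,k}\subseteq Q$. A pair $(x,y)$ \emph{refutes} it if $x\notin\bigcup_nX_n$, or if for some $n,k$ we have $x\in X_n$ and exactly one of $x\in E_{n,k}$ and $y\in N_k$ holds. Schemes are coded by reals, and refutation is absolute. A partial function from $Q$ to $Q$ lies outside $\dec(\eta,\xi)$ iff every scheme is refuted by a pair in its graph.

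Suppose that $f\notin\dec(\eta,\xi)$. Fix a name $\dot b$ for a function that assigns to each scheme a refuting pair in the graph of $f$. In $V$, choose for each nice name $\sigma$ for a real a nice name $\tau(\sigma)$ for $\dot b(\sigma)$, where $\dot b$ has a default value on other reals. There is a $\delta<\omega_2$ of cofinality $\omega_1$ such that $\tau$ sends $\PP_\delta$-names to $\PP_\delta$-names. The values of $\tau(\sigma)$, for those $\PP_\delta$-names $\sigma$ whose values are schemes, form the graph of a restriction $f'$ of $f$ which belongs to $V[G_\delta]$.

In $V[G_\delta]$ we have $f'\notin\dec(\eta,\xi)$. But $(f')\pre$ holds in $V[G]$, which is an extension of $V[G_\delta]$ by an adequate iteration. This contradicts Theorem~\ref{generic1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{con}(b)]
Let $\kappa$ be supercompact. By \cite{laver}, there is a function $\ell:\kappa\to\kappa$ such that for each cardinal $\lambda\ge\kappa$ there is an elementary $j:V\to M$ with critical point $\kappa$ and
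$$j(\kappa)>\lambda,\qquad M^\lambda\subseteq M,\qquad j(\ell)(\kappa)=\lambda.$$
Let $\PP\subseteq V_\kappa$ be the finite support iteration of length $\kappa$ which uses $\Fn(\ell(\gamma),2)$ at inaccessible stages $\gamma$, and $\KK$ at all other stages.

In $V[G]$, let $f:X\to Y$ be a function between metric spaces with $f\pre$. We may assume that the underlying sets are subsets of a cardinal $\lambda\ge\kappa$. Take $j$ as above. Since $\PP$ is ccc, $M[G]$ is closed under $\lambda$-sequences in $V[G]$. So it contains $f$ and the two metric spaces.

The first $\kappa$ stages of $j(\PP)$ form $\PP$. In $M[G]$, the quotient is $\Fn(\lambda,2)$ followed by an adequate iteration. Let $H$ be generic for this quotient over $V[G]$. Since $j$ fixes the conditions of $\PP$, it extends to an elementary $j:V[G]\to M[G][H]$. Thus $j(f)\pre$ in $M[G][H]$.

The map $j\rs\lambda$ belongs to $M$, and $j$ fixes the reals of $V[G]$. So $j\rs X$ and $j\rs Y$ are isometric embeddings into $j(X)$ and $j(Y)$ which belong to $M[G][H]$, and $j(f)(j(x))=j(f(x))$ for $x\in X$. Hence $f$ is a copy of a restriction of $j(f)$, and $f\pre$ holds in $M[G][H]$. Theorem~\ref{generic2}, applied in $M[G]$, gives $f\in\dec(\eta,\xi)$ there. Finally, $M[G]$ and $V[G]$ have the same subsets of $X$ and $Y$ and the same countable sequences of them. So $f\in\dec(\eta,\xi)$ in $V[G]$.
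\end{proof}

Large cardinals also give the conjecture outright for definable domains.

\begin{corollary}
Assume that there is a proper class of Woodin cardinals. Then \eqref{DC} holds whenever $X$ is a projective subset of a Polish space and $Y$ is separable metrizable.
\end{corollary}

\begin{proof}
Assume $X,Y\subseteq Q$ and $f\pre$. The graph of $f$ is projective. The statement that its definition defines a function with this preimage property is also projective. By Woodin's theorem, projective statements are absolute for set forcing under our hypothesis \cite{larson}. So in every generic extension, $f$ is a restriction of a function with the preimage property. Now apply Theorem~\ref{generic1}.
\end{proof}

\section{Counterexamples}

Let $\xi\ge2$, so that complements of countable sets are $\Sg{1+\xi}$. In both examples we obtain $f^{-1}\Sg{1+\xi}\subseteq\Sg{1+\xi}$ and $f\notin\dec(1,\xi)$. This refutes \eqref{DC} for all $1\le\eta\le\xi$.

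\begin{proof}[Proof of Theorem~\ref{sharp}(a)]
Let $Y=[0,1]\times2$ with the lexicographic order topology. This is the split interval, which is compact and perfectly normal. Each of its open sets is a countable union of intervals. By induction, each $\Sg\beta$ subset of $Y$ differs by a countable set from some $B\times2$, with $B$ a $\Sg\beta$ subset of $[0,1]$.

Index by $a\in[0,1]$ all sequences $(X_n,\theta_n)_{n<\omega}$ in which the $X_n$ are Borel sets covering $[0,1]^2$ and $\theta_n<\xi$. For the $a$-th sequence, choose an $n$ such that the section $(X_n)_a$ is uncountable, and a Cantor set inside this section. Let $S_a$ be a $\Pg{1+\theta_n}$ subset of the Cantor set which is not $\Sg{1+\theta_n}$ in it. Define
$$f(a,u)=(a,\chi_{S_a}(u)).$$

If $A\subseteq Y$ is $\Sg{1+\xi}$, then there are a $\Sg{1+\xi}$ set $B$ and a countable set $N$ with
$$f^{-1}(A)=\bigl((B\setminus N)\times[0,1]\bigr)\cup\bigcup_{a\in N}(\{a\}\times T_a),$$
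where each $T_a$ is $\emptyset$, $[0,1]$, $S_a$ or $[0,1]\setminus S_a$. So $f^{-1}(A)$ is $\Sg{1+\xi}$. On the other hand, the preimage of the open set $\{y:y>(a,0)\}$ has section $S_a$ at $a$. So the $a$-th sequence does not witness $f\in\dec(1,\xi)$.
\end{proof}

The second example is a Luzin set for a finer topology, in the spirit of the sets with short Borel hierarchies in \cite{miller79}.

\begin{proof}[Proof of Theorem~\ref{sharp}(b)]
For $1\le\beta<\omega_1$, we construct a separable metrizable space $Z_\beta$, a finer Polish topology $\tau_\beta\subseteq\Sg{\beta+1}(Z_\beta)$, and a partition of $Z_\beta$ into nonempty $\tau_\beta$-open sets $A_\beta$ and $N_\beta$. Borel classes refer to the coarser topology and category to the finer one. We require:
\begin{enumerate}
\item[$(*)$] every $\Sg\beta$ set which is comeager in $A_\beta$ is nonmeager in $N_\beta$.
\end{enumerate}
Let $Z_1=\omega+1$ with the order topology, let $\tau_1$ be discrete, and let $A_1=\{\omega\}$. For $\beta>1$, put
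$$A_\beta=\prod_jN_{\beta_j},\qquad T_i=A_{\beta_i}\times\prod_{j\ne i}N_{\beta_j},\qquad N_\beta=\bigcup_iT_i.$$
Let $Z_\beta=A_\beta\cup N_\beta$, as a subspace of $\prod_jZ_{\beta_j}$. Give each of the $\Pg\beta$ sets $A_\beta$ and $T_i$ the product of the topologies $\tau_{\beta_j}$, and let $\tau_\beta$ be their topological sum.

To check $(*)$, let $B\in\Sg\beta$ be comeager in $A_\beta$. For some $\beta'<\beta$, a $\Pg{\beta'}$ set $P\subseteq B$ is comeager in a basic open box of $A_\beta$. Choose a coordinate $i$ with $\beta_i=\beta'$ which the box does not restrict. By the Kuratowski-Ulam theorem, for nonmeager many $y\in\prod_{j\ne i}N_{\beta_j}$ the section $P_y$ is comeager in $N_{\beta'}$. By $(*)$ for its complement, such a section is nonmeager in $A_{\beta'}$. Hence $P$ is nonmeager in $T_i$.

Now put $\beta=1+\xi$ and $Z=\prod_jZ_{\beta_j}$, and let $\tau$ be the product of the $\tau_{\beta_j}$. Then $\tau\subseteq\Sg\beta(Z)$ is a Polish topology without isolated points. By CH there is an uncountable $X\subseteq Z$ that meets every $\tau$-meager set in a countable set. Give $X$ the topology of $Z$, and let $f:X\to(Z,\tau)$ be the inclusion. On $X$, every $\tau$-Borel set differs from a $\tau$-open set by a countable set. So its preimage is $\Sg\beta$.

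If $f\in\dec(1,\xi)$, then $f$ is $\Sg{\beta'}$-measurable on some uncountable $X'\subseteq X$, with $\beta'<\beta$. The set $X'$ is nonmeager, so it is nonmeager in every nonempty open subset of some basic $\tau$-open box. Choose an unrestricted coordinate $i$ with $\beta_i=\beta'$, and a $\Sg{\beta'}$ set $B\subseteq Z$ that agrees with $\{z:z_i\in A_{\beta'}\}$ on $X'$. The symmetric difference of these two sets has the Baire property and misses $X'$, so it is meager in the box. By the Kuratowski-Ulam theorem, some section of $B$ differs from $A_{\beta'}$ by a meager set. This contradicts $(*)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{andretta} A. Andretta, \textit{The SLO principle and the Wadge hierarchy}, in: Foundations of the Formal Sciences V, Studies in Logic 11, College Publications, London, 2007, 1--38.

\bibitem{BB} T. Banakh and B. Bokalo, \textit{On scatteredly continuous maps between topological spaces}, Topology Appl. 157 (2010), 108--122.

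\bibitem{CMS} R. Carroy, B. D. Miller, and D. T. Soukup, \textit{The open dihypergraph dichotomy and the second level of the Borel hierarchy}, arXiv:1803.03205.

\bibitem{DKSZ} L. Ding, T. Kihara, B. Semmes, and J. Zhao, \textit{Decomposing functions of Baire class $2$ on Polish spaces}, arXiv:1805.11796.

\bibitem{fleissner} W. G. Fleissner, \textit{An axiom for nonseparable Borel theory}, Trans. Amer. Math. Soc. 251 (1979), 309--328.

\bibitem{GKN} V. Gregoriades, T. Kihara, and K. M. Ng, \textit{Turing degrees in Polish spaces and decomposability of Borel functions}, J. Math. Log. 21 (2021); arXiv:1410.1052.

\bibitem{hansell} R. W. Hansell, \textit{Borel measurable mappings for nonseparable metric spaces}, Trans. Amer. Math. Soc. 161 (1971), 145--169.

\bibitem{JR} J. E. Jayne and C. A. Rogers, \textit{First level Borel functions and isomorphisms}, J. Math. Pures Appl. 61 (1982), 177--205.

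\bibitem{KMS} M. Ka\v cena, L. Motto Ros, and B. Semmes, \textit{Some observations on `A new proof of a theorem of Jayne and Rogers'}, Real Anal. Exchange 38 (2012/2013), 121--132.

\bibitem{kechris} A. S. Kechris, Classical Descriptive Set Theory, Graduate Texts in Mathematics 156, Springer-Verlag, 1995.

\bibitem{kihara} T. Kihara, \textit{Decomposing Borel functions using the Shore-Slaman join theorem}, Fund. Math. 230 (2015), 1--13.

\bibitem{larson} P. B. Larson, The Stationary Tower, University Lecture Series 32, Amer. Math. Soc., 2004.

\bibitem{laver} R. Laver, \textit{Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing}, Israel J. Math. 29 (1978), 385--388.

\bibitem{louveau} A. Louveau, \textit{A separation theorem for $\Sigma^1_1$ sets}, Trans. Amer. Math. Soc. 260 (1980), 363--378.

\bibitem{LSR} A. Louveau and J. Saint Raymond, \textit{Borel classes and closed games: Wadge-type and Hurewicz-type results}, Trans. Amer. Math. Soc. 304 (1987), 431--467.

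\bibitem{marks} A. Marks, seminar talk on joint work with A. Day, University of Oxford, 24 February 2021; abstract at \texttt{www.maths.ox.ac.uk/node/38250}.

\bibitem{miller79} A. W. Miller, \textit{On the length of Borel hierarchies}, Ann. Math. Logic 16 (1979), 233--267.

\bibitem{miller81} A. W. Miller, \textit{Some properties of measure and category}, Trans. Amer. Math. Soc. 266 (1981), 93--114.

\bibitem{moschovakis} Y. N. Moschovakis, Descriptive Set Theory, second edition, Amer. Math. Soc., 2009.

\bibitem{motto} L. Motto Ros, \textit{On the structure of finite level and $\omega$-decomposable Borel functions}, J. Symbolic Logic 78 (2013), 1257--1287.

\bibitem{PS} J. Pawlikowski and M. Sabok, \textit{Decomposing Borel functions and structure at finite levels of the Baire hierarchy}, Ann. Pure Appl. Logic 163 (2012), 1748--1764.

\bibitem{semmes} B. Semmes, A game for the Borel functions, Ph.D. thesis, University of Amsterdam, 2009.

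\bibitem{SS} R. A. Shore and T. A. Slaman, \textit{Defining the Turing jump}, Math. Res. Lett. 6 (1999), 711--722.

\bibitem{solecki} S. Solecki, \textit{Decomposing Borel sets and functions and the structure of Baire class 1 functions}, J. Amer. Math. Soc. 11 (1998), 521--550.

\bibitem{vaught} R. Vaught, \textit{Invariant sets in topology and logic}, Fund. Math. 82 (1974), 269--294.

\end{thebibliography}
\end{document}
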